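# The 2/3-conjecture holds for all large trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Havet, Reed, Stein and Wood conjectured that every graph of minimum degree at least $\lfloor 2k/3\rfloor$ and maximum degree at least $k$ contains each tree with $k$ edges. We prove this for all sufficiently large $k$. The degree bounds are exact, the tree may have any maximum degree, and the host graph may have any order.

## 1. Introduction

Which degree conditions force a graph to contain every tree with $k$ edges? We begin with the main answers that have been proposed.

**Minimum degree.** Minimum degree $k$ allows a greedy embedding, and $K_k$ shows that $k-1$ is not enough.

**Average degree.** Erdős and Sós conjectured that average degree above $k-1$ suffices. A proof was found by GPT-6 Astra in 2026; see [17, 18].

**Median degree.** Loebl, Komlós and Sós conjectured that median degree $k$ suffices. An approximate version was proved for dense graphs in [13] and for all graphs in [7].

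**Maximum and minimum degree.** In 2016, Havet, Reed, Stein and Wood [6] suggested that one vertex of degree $k$ can make up for a much smaller minimum degree.

**Conjecture 1.1 (the 2/3-conjecture).** Every graph $G$ with $\delta(G)\ge\lfloor 2k/3\rfloor$ and $\Delta(G)\ge k$ contains each tree with $k$ edges.

Stars show that $\Delta(G)\ge k$ is necessary. The minimum degree bound is sharp as well [6]. For $3\mid k$, join a vertex to the centres of three stars of order $k/3$. This tree does not embed in two copies of $K_{2k/3-1}$ plus a universal vertex.

The conjecture is known to hold if the maximum degree is very large or the minimum degree is at least $(1-\gamma)k$, for a small absolute constant $\gamma$ [6]. Besomi, Pavez-Signé and Stein [2] proved an approximate version for trees of small maximum degree in dense hosts. Reed and Stein [16] settled the case $|G|=k+1$ for large $k$. Pokrovskiy, Versteegen and Williams [15] proved it for trees of constant maximum degree and large $k$. Related conjectures, which trade minimum degree for maximum degree, are studied in [2, 3, 5, 8].

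**Our result.** We remove all restrictions on the tree and on the host.

**Theorem 1.2.** There is $k_0$ such that for all $k\ge k_0$, every graph $G$ with $\delta(G)\ge\lfloor 2k/3\rfloor$ and $\Delta(G)\ge k$ contains each tree with $k$ edges.

We argue by contradiction along a sequence of counterexamples. Section 2 cuts the tree into *seeds* and *shrubs*, as in [1, 7, 13]. Section 3 controls the sparse part of the host. It plays the role of Pokrovskiy's hyperstability theorem [14], but works for trees of any degree. In Section 4 we pass to a graph limit, where duality turns the embedding problem into an inequality about *prices*. This is a dual counterpart of the fractional skew matchings of [5].

The main difficulty comes from tree vertices of linear degree, which cannot be spread over several places. Section 5 develops tools for them. Section 6 treats the two situations in which the tree has no room to spare. Theorem 1.2 is proved in Section 7.

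## 2. Preliminaries

### 2.1 Conventions

Suppose Theorem 1.2 fails. Then for infinitely many $k$ there are a $k$-edge tree $T$ and a $T$-free graph $G$ with $\delta(G)\ge\lfloor 2k/3\rfloor$ and a vertex $x$ of degree at least $k$. Fix a set $A$ of $k$ neighbours of $x$. All objects depend on $k$, and we pass to subsequences without comment. The *mass* of a set $X$ is $\|X\|=\lim|X|/k$. We call $X$ *linear* if $\|X\|>0$, and *bounded* if $|X|=O(k)$.

Any partial embedding of a tree with at most $\lfloor 2k/3\rfloor$ edges, defined on a subtree, can be completed greedily. If a vertex of $T$ is mapped to $x$, its leaves can be embedded last. Hence the leaves at any one vertex have mass at most $1/3$.

Let $P,Q$ be the colour classes of $T$, named as convenient. The *branches* at $y$ are the components of $T-y$. Let $z$ be a vertex whose branches have order at most $(k+1)/2$. We say that $T$ *has three thirds* if three branches at $z$ have mass $1/3$. We often use the following fact.

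**(2.1)** Numbers in $[0,\frac12]$ with sum at most $1$ can be split into two groups with sums below $2/3$, unless three of them equal $1/3$.

### 2.2 Seeds and shrubs

Let $\beta\to0$ slowly. Delete $O(1/\beta)$ vertices so that the remaining pieces have order at most $\beta k$. Include $z$, any constant number of prescribed vertices, and all branching vertices of the subtree spanned by the deleted set. Each piece then has at most two neighbours.

If a piece has two neighbours, let $v_1\dots v_m$ be the path through it. If $m\le6$, delete the whole path. Otherwise delete $v_1$ and $v_m$, and also $v_{m-1}$ if $m$ is even.

The deleted vertices are the *seeds*, and the remaining components are the *shrubs*. A shrub with two neighbours lies between two seeds at even distance. We regard these as one *double seed*. The seeds then form a tree, the *skeleton*, and every shrub hangs from one seed by its *root*. Double seeds carry mass $0$, have degree two in the skeleton, and are pairwise non-adjacent. As $\beta\to0$ slowly, for every $\zeta>0$ there is $h$ such that all but $h$ seeds have total degree at most $\zeta k$.

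A vertex of a shrub is *even* or *odd* according to its distance from the root. For a family of shrubs, let $\ell$ and $n$ be the masses of its even and odd vertices. Let $r\le\min\{\ell,n\}$ be the mass of the roots of its non-leaf shrubs. A subscript $y$, $P$ or $Q$ refers to the shrubs of the seed $y$, of all seeds in $P$, or of all seeds in $Q$. Thus
$$\|Q\|=\ell_P+n_Q,\qquad \|P\|=\ell_Q+n_P .$$
We put $\nu=n_P+n_Q$.

### 2.3 Two ways of cutting the tree

Call $T$ *splittable* if $z$ has at most $(\frac13+o(1))k$ branches, and some $o(k)$ of them have total mass at least $1/3$. This holds if $\ell_z,n_z\le1/3$. It also holds if a colour class has mass $0$, since then only $o(k)$ branches are not leaves.

**Lemma 2.1.** Let $c_1,c_2>0$ with $c_1+c_2>1/3$. Suppose $T$ is splittable and does not have three thirds. Then the branches at $z$ can be split into two groups, each of mass above $1/3$, such that the roots in group $j$ have mass below $c_j$.

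*Proof.* Say $c_1\ge c_2$, and fix $c\in(\frac16,c_1)$ with $c+c_2>1/3$. Call a branch *large* if it is one of the given $o(k)$ branches or has more than $\sqrt k$ vertices, and *small* otherwise. Put the smallest small branches into group 2 until at most $ck$ remain, and let $m$ be their mass. If $m=0$ but the small branches have positive mass, add a few more, so that $m$ is positive and tiny. The roots used have mass below $\min\{c_2,\frac16\}$.

If $m\ge1/6$, we have used a non-leaf. So the remaining small branches have mass at least $2c>1/3$, and we add all large branches to group 2.

If $0<m<1/6$, add one large branch of mass above $\frac13-m$, if there is one. Otherwise add large branches until the mass exceeds $1/3$. In both cases the mass stays below $2/3$. If $m=0$, use (2.1). ∎

The next lemma is a strict form of a recolouring argument from [2, 6].

**Lemma 2.2.** Suppose $0<\|P\|\le1/3$ and $|\ell_y-n_y|\le1/3$ for all seeds $y$. Then there are a seed $z'$ and a partition of its branches into two groups such that, after swapping the colours in one group, both colours have mass above $1/3$. One group contains all shrubs of $z'$, except for a family of arbitrarily small mass.

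*Proof.* Count vertices of $Q$ positively and vertices of $P$ negatively. The signed mass of $T$ is some $D\in[\frac13,1)$. Direct each edge towards a side of signed mass at least about $D/2$, and let $z'$ be a sink. We prescribe $z'$ as a seed. Each of its branches has signed mass at most $D/2$. We need branches whose signed mass lies strictly between $\frac12(D-\frac13)$ and $\frac12(D+\frac13)$.

Treat the shrubs of $z'$ as one piece, and every other branch as its own piece. Suppose $D>1/3$. A single piece that exceeds the lower bound will do. If there is none, add positive pieces until the lower bound is exceeded. The sum is then at most $D-\frac13<\frac12(D+\frac13)$. If $D=1/3$, take some positive non-shrub branches, or else a small positive family of shrubs. ∎

## 3. Bounded sets

Let $D(S,\eta)$ be the set of vertices with at least $\eta k$ neighbours in $S$. The *$\eta$-closures* of $S$ are $S^0=S$ and $S^{i+1}=S^i\cup D(S^i,\eta)$.

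**Lemma 3.1.** Let $\eta,\varepsilon>0$, and suppose $D(S,\eta)$ is bounded whenever $S$ is. For every bounded $S$ there is $m$ with the following property. Let $F$ be a rooted forest and $U\subseteq V(G)$, with $|F|+|U|\le(\frac23-\eta-5\varepsilon)k$. Then any injection of the roots into $V(G)\setminus(S^m\cup U)$ extends to an embedding of $F$ that avoids $S\cup U$.

*Proof.* Fix $i$ and a set $U'$ of at most $(\frac23-\eta-5\varepsilon)k$ used vertices. Repeatedly delete from $G-S^i-U'$ a vertex of degree below $\varepsilon k$. Let $Z$ be the deleted set and $C$ the remaining graph.

On average, a vertex of $Z$ has at most $2\varepsilon k$ neighbours in $G-S^i-U'$, and so at least $(\eta+2\varepsilon)k$ in $S^i$. Hence a constant proportion of $Z$ lies in $D(S^i,\eta)$, and $Z$ is bounded. Cut $Z$ into consecutive blocks of $\varepsilon k$ vertices. Each vertex of $Z$ has at least $\eta k$ neighbours in $S^i$ and the earlier blocks. So $Z\subseteq S^{i'-1}$ for some $i'$ depending only on $i$.

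Every vertex outside $S^{i'}$ has at least $\varepsilon k$ neighbours in $C$. Thus, if the embedded part of $F$ avoids $S^{i'}$, we can embed $\varepsilon k$ further vertices avoiding $S^i$. Use $1/\varepsilon$ such rounds. ∎

By considering the worst set $S$ for each $k$, we see that $m$ and $|S^m|/k$ are bounded in terms of $|S|/k$.

**Lemma 3.2.** If $S$ is bounded and $\eta>0$, then $D(S,\eta)$ is bounded.

*Proof.* Suppose not. Let $\theta>0$ be the supremum of those $\eta\le0.6$ for which this fails along some subsequence. Fix $\varepsilon\ll\theta$ and a bounded $S$ such that $Y=D(S,\theta-\varepsilon)\setminus S$ satisfies $|Y|/k\to\infty$.

Let $K$ be a large constant. Repeatedly delete vertices of $S$ with fewer than $Kk$ neighbours in $Y$, and vertices of $Y$ with fewer than $(\theta-2\varepsilon)k$ neighbours in $S$. Only a bounded part of $Y$ is lost. If $\theta>0.51$, we now embed $T$ greedily, with its smaller class in $S$.

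Otherwise put $\mu=\frac23-\theta-6\varepsilon$. Take a minimal subtree $T_0$ such that all components of $T-E(T_0)$ have at most $\mu k$ vertices. The components containing a leaf of $T_0$ and its neighbour together have more than $\mu k$ vertices. So $T_0$ is a star or $|T_0|\le(1-2\mu)k+5$. Either way, its smaller class has fewer than $(\theta-3\varepsilon)k$ vertices.

Embed $T_0$ greedily, with this class in $S$ and the other in $Y$. Neighbours outside $T_0$ of the first class also go to $Y$. Whenever we use a vertex of $Y$, we choose it outside the closure that Lemma 3.1, with $\eta=\theta+\varepsilon$, gives for $S$ and the used vertices. We then immediately embed the part of $T-E(T_0)$ hanging from it. This embeds $T$, a contradiction. ∎

A bounded set $Z$ is *remote from* a bounded set $N$ if every closure of $N$, for every $\eta>0$, contains only $o(k)$ vertices of $Z$. Then each closure of $N$ sends $o(k^2)$ edges to $Z$. So $D(Z,\eta)$ is also remote from $N$, and it follows that remoteness is symmetric.

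**Lemma 3.3.** If $T$ is splittable, then no vertex $h$ has disjoint linear sets $N_1,N_2$ of neighbours that are remote from each other and satisfy $\|N_1\|+\|N_2\|>1/3$.

*Proof.* Map $z$ to $h$ and apply Lemma 2.1 with $c_j=\|N_j\|$. By Lemma 3.1, group 2 can be embedded with its roots in $N_2$, avoiding any fixed closure of $N_1$. By diagonalising, we can make its image remote from $N_1$. By symmetry, Lemma 3.1 then embeds group 1, with its roots in $N_1$, avoiding this image.

If $T$ has three thirds, distribute the other branches among the three big ones, and let group 2 consist of the two smallest parts. It has at most $\lfloor2k/3\rfloor$ vertices. Embed all but $\varepsilon k$ of them as before, and the rest greedily. Then embed group 1, taking these last vertices as $U$. ∎

## 4. The limit graph

### 4.1 Points and positions

Put $S_1=A$ and $S_{i+1}=S_i\cup D(S_i,1/i)$, omitting $x$. These sets are bounded by Lemma 3.2. Give each vertex measure $1/k$.

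We use the compactness theorem of Lovász and Szegedy [11, 12]: every sequence of graphs has a subsequence that, suitably labelled, converges in cut norm to a measurable kernel. Diagonalising over $i$, we obtain an atomless $\sigma$-finite space $\Omega=\bigcup\Omega_i$ and a symmetric function $W:\Omega^2\to[0,1]$ such that $G[S_i]$ converges to $W$ on $\Omega_i^2$. We write $|\cdot|$ for the measure and $A$ for $\Omega_1$, so $|A|=1$.

Null sets are ignored throughout. All chosen points are generic, that is, Lebesgue points taken from sets of positive measure.

Points $u,v$ are *adjacent* if $W(u,v)>0$. Let $\bar N(u)$ be the set of neighbours of $u$, and put $\deg u=\int W(u,\cdot)$. Two points *touch* if they have common neighbours. Let $N_2(u)$ be the set of points touching $u$. Any two neighbours of a point touch, and every component of $\Omega$ meets $A$.

Different vertices near the same point can have different neighbourhoods. To model this, multiply $\Omega$ by $[0,1]^{\mathbb N}$. A *position* is a point $u$ together with a previously unused index $i$, and
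$$N(u)=\{(w,\xi):\xi_i<W(u,w)\}.$$
Thus $|N(u)|=\deg u$, and $N(u)$ is independent of all earlier choices. The vertex $x$ is a special position, with $N(x)=A$.

A point is *leaky* if its degree is below $2/3$. The missing neighbours lie *outside* every $S_i$. For a leaky position $u$, we enlarge $N(u)$ to measure $2/3$ by adding new leaky points, private to $u$. Leaky points will be excluded in Section 7.1.

Call $u,v$ *near* if $|N(u)\cup N(v)|\le1$, and *far* otherwise. If they are near, then $|N(u)\cap N(v)|\ge\frac13$ and $|N(u)\setminus N(v)|\le\frac13$.

Let $|U|\le1$. A position $u$ is *trapped* by $U$ if $N(u)\subseteq U$. A point $w$ is trapped if it is not leaky and $\bar N(w)\subseteq U$. Write $\operatorname{Tr}(U)$ for the set of trapped points, and put
$$e_U(u)=|N(u)\setminus\operatorname{Tr}(U)|.$$
Any two trapped points or positions are near, with overlap at least $\frac43-|U|$. Points outside $U$ have no neighbours in $\operatorname{Tr}(U)$. In statements about $\operatorname{Tr}(U)$ we may assume $U\subseteq\Omega$, by keeping only the points whose whole fibre lies in $U$.

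### 4.2 Placements and prices

A *placement* maps the skeleton homomorphically to finitely many positions. Several seeds may share a position. At most one seed, not a double one, goes to $x$.

We sort the shrubs at each position into three *classes*: leaves, other shrubs with more even than odd vertices, and the rest. Classes may be subdivided.

A *route* for a class at $u$ is a walk $w_0w_1w_2$ with $w_0\in N(u)$. It puts the roots on $w_0$, the odd vertices on $w_1$, and the other even vertices on $w_2$. Leaves need only $w_0$. From a leaky point, a route or a placement may continue outside, and then all descendants stay outside.

A *price* is a non-zero integrable function $p\ge0$, and we write $\Pi=\int p$. The *cost* of a non-leaf class is the essential infimum over its routes of
$$r\,p(w_0)+n\,p(w_1)+(\ell-r)\,p(w_2).$$
Leaves cost $\ell\,p(w_0)$, and vertices outside cost nothing. Cost is homogeneous and superadditive in $p$. By approximation, we may allow $w_2=w_0$. A placement is *good* if its total cost is below $\Pi$ for every price.

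Choosing a distribution of bounded density on the routes of each class gives a *load*, namely the density of the mass placed on each point.

**Lemma 4.1.** If some classes have total cost below $c\Pi$ for every price, then they have a load that is everywhere at most $c-\eta$, for some $\eta>0$.

*Proof.* The loads form a convex subset of $L^1$. Suppose that for some $\eta>0$ it has distance zero from $\{f\le c-\eta\}$. Then we can make the load on $\{f>c-\eta/2\}$ arbitrarily small. Replace the few routes that put mass there by random walks, which have bounded density. The new load is at most $c-\eta/3$.

Otherwise, the Hahn–Banach theorem gives prices $p_j$ with $\int p_j=1$ and cost at least $c-1/j$. By Komlós's theorem [9], a sequence bounded in $L^1$ has a subsequence whose Cesàro means converge almost everywhere. The limit $p$ has $\int p\le1$ by Fatou's lemma. Its cost is at least $c$, by concavity and Egorov's theorem. This is a contradiction. ∎

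**Proposition 4.2.** Suppose a subtree of $T$ has a good placement. If there are leaky points, suppose also that some seed $y$ at a non-leaky position has shrubs of mass above $1/3$. Then the subtree embeds in $G$, and the seed placed at $x$, if any, is mapped to $x$.

The embedding can avoid any given $o(k)$ vertices. If all routes put their mass inside a set $U$, it can be chosen to use at most $\varepsilon k$ vertices outside $U$, for any fixed $\varepsilon>0$.

*Proof.* First assume there are no leaky points. Take a load that is at most $1-\eta$, by Lemma 4.1. We may assume that its routes lie in some $\Omega_i$ and only use steps with $W\ge d>0$. Choose $\zeta$ much smaller than $\eta$, $d$ and the reciprocals of the densities. Call the $h$ seeds of largest degree *heavy*, where the others have total degree at most $\zeta k$. Let $\varepsilon\ll\zeta,2^{-h}$.

Partition $\Omega_i$ into small equal cells, and take corresponding clusters in $G$. For a fine partition, $W$ is nearly constant on almost all pairs of cells. These pairs are $\varepsilon$-regular in $G$ for large $k$. By genericity, the same holds for the pairs of cells used by the skeleton. It also holds for almost all pairs formed by the cell of a position $u$ and a cell $c$, with density $d_{uc}$ close to $W(u,\cdot)$ on $c$. Discard the few routes that use other pairs.

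Embed the seeds one by one in the clusters of their positions. Choose each image typical to the clusters of its neighbours and to almost all clusters $c$. For a heavy seed, require typicality also to the large regions into which the neighbourhoods of the earlier heavy seeds divide $c$. Discard clusters that fail for some heavy seed. For each other seed, discard the clusters that fail for it.

Assign to each shrub a random triple of clusters, according to its remaining routes. Shrubs have order $o(k)$, so the demands on the clusters are concentrated. In each cluster, set aside a random reserve of proportion $\eta/10$.

Consider a set $I$ of heavy seeds. Their roots demand at most
$$\Bigl(1-\frac\eta2\Bigr)\Bigl(1-\prod_u(1-d_{uc})\Bigr)|c|$$
vertices of $c$, where $u$ runs over the positions of $I$. By typicality, their neighbourhoods cover at least $(1-\prod_u(1-d_{uc}))|c|$ vertices of $c$, up to a negligible error. The total demand on $c$ is at most $(1-\eta/2)|c|$.

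Hall's theorem therefore gives disjoint pools in $c$, outside the reserve. There is one pool inside the neighbourhood of each heavy seed that has roots in $c$, and one pool for the non-root vertices. Each pool exceeds its demand by $\eta d|c|/(100h)\gg\varepsilon|c|$. Roots at other seeds go to the reserve, and fill a negligible part of it.

Now embed the shrubs one at a time. Choose each image typical to the unused part of the pool of its children. In a shrub between two seeds, the vertex adjacent to the second seed goes to the reserve of the root's cluster, inside the neighbourhood of that seed. We choose its parent typical to this set. The additional statements follow from the construction.

Now suppose there are leaky points, and root the tree at $y$. Let $S$ be the union of the clusters, and take $S^m$ from Lemma 3.1. Any bounded set sends $o_j(1)k^2$ edges from outside $S_j$ to $S$, as $j\to\infty$. So almost all vertices of a leaky cluster have nearly all their missing neighbours outside any given bounded set.

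When choosing the heavy seeds, we can thus reserve disjoint private neighbourhoods outside $S^m$. Whenever another vertex must send children outside, we choose it with many unused neighbours outside $S^m$, and embed the children there. All deeper descendants are postponed.

First treat everything except the shrubs of $y$. The postponed part has mass below $2/3$, so Lemma 3.1 embeds it. Then treat the shrubs of $y$ in the same way in three rounds, adding all used vertices to $S$ before each round. ∎

The proof also applies to the limit of a bounded subgraph of linear minimum degree. There we may mark a second vertex besides $x$, and use it as a position with its actual neighbourhood.

## 5. Estimating costs

### 5.1 Levels and credit

Fix a price $p$, with decreasing rearrangement $p^*$. Take nested sets $U_t$ of measure $t$ on which $p$ is largest. Put $M=p^*(\frac23-)\le\frac32\Pi$, and let $q_u\le M$ be the essential infimum of $p$ on $N(u)$.

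A *greedy* vertex goes to a cheapest neighbour of its parent, and so costs at most $M$. A *connector with option $\theta$* goes to a cheapest point of some set of measure at least $\theta$, and so avoids $U_t$ for $t<\theta$. Vertices not otherwise mentioned are greedy. The *credit at level $t$* is the mass put outside $U_t$.

Write the cost and $\Pi$ as integrals against $-dp^*$. This shows that the cost of $T$ is below $\Pi$ if both of the following hold.

**(a)** For each $t<2/3$, the connectors with option at most $t$ have mass below $t$.

**(b)** For each $t\in[\frac23,1]$, the credit at level $t$ exceeds $1-t$.

If (b) is known only for $t<1$, the conclusion still holds unless $p$ is a multiple of the indicator of a set of measure $1$. A placement whose cost is below $\Pi$ for all other prices is *nearly good*. It is then good if it has an *exit* from every set $U$ of measure $1$, that is, if positive mass can be put outside $U$.

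We use three routes for shrubs at a position $u$.

- The *even route* is available if $u$ is not trapped by $U_t$. It puts all even vertices outside $U_t$, and has credit $\ell$. It is available at $x$ for all $t<1$.
- The *odd route* puts the roots on untrapped points and the odd vertices outside $U_t$. It has credit $n$, and $r$ connectors with option $e_{U_t}(u)$. This option is at least $1/3$ if $u$ is near a point outside $U_t$.
- The *deep route* puts the roots on a point $w_0$, and the other even vertices on a point outside $U_t$ that is near $w_0$. It has credit $\ell-r$, and $n$ connectors with option $1/3$.

We may apply a route to any fraction of a class. In particular, we have the following.

**(5.1)** Credit above $1/3$ at level $1$ suffices if all options are at least $1/3$ and the connectors have less mass than the credit. Equal mass is allowed if all options exceed $1/3$.

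**(5.2)** Suppose both colours are linear. Place a seed $y\in P$ with $\ell_y>0$ at $x$, all $Q$-seeds at a point $v\in A$ with neighbours outside $A$, and the other $P$-seeds at neighbours of $v$. Then there is an exit from every $U$ of measure $1$.

Indeed, if $U\ne A$, use the even route at $x$. If $U=A$, note that the vertices of $P$ can be put on $N(v)$.

**Lemma 5.1.** Suppose that for every price there are disjoint families $\mathcal A,\mathcal B$ of shrubs, and numbers $c_1>0$, $c_2\ge0$, $\kappa<1$, $\theta>\kappa c_1$ and $\gamma>0$, with $c_1+c_2>1/3$ and the following properties.

- At every level $t\in[\frac23,1)$, the family $\mathcal A$ can have credit $c_1$, using at most $\kappa c_1$ connectors with option $\min\{\theta,1-t\}$.
- At every such level $t\le1-c_1+\gamma$, the family $\mathcal B$ can have credit $c_2$, using at most $c_2$ connectors with option $1-t$.

Then the placement is nearly good.

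*Proof.* Shrink $\mathcal B$, and then $\mathcal A$ if necessary, until $\kappa c_1+c_2<\frac13<c_1+c_2$. Spread $\mathcal A$ uniformly over $[0,c_1]$ and $\mathcal B$ over $[c_1,c_1+c_2]$. The shrubs at $\tau$ use level $\max\{\frac23,1-\tau/(1+\varepsilon)\}$. This gives (b) for $t<1$.

For $t<1/3$, the connectors from $\mathcal A$ with option at most $t$ have mass below $t$. Those from $\mathcal B$ only appear if $(1+\varepsilon)t>c_1$, and then the total is at most $(1+\varepsilon)t-(1-\kappa)c_1$. So (a) holds for small $\varepsilon$. ∎

**Lemma 5.2.** Let both colours be linear. Let $|U|\le1$, and suppose $Y=\operatorname{Tr}(U)$ satisfies $Y\not\subseteq U$ and $|Y|>|U|-\frac13$. Then $T$ has a good placement, with all $Q$-seeds at a trapped point, in each of these cases:

(i) $|U|<1$, and $\|P\|,\|Q\|>1/3$;

(ii) $\nu>1/3$, $\|Q\|>1/3$, $r_Q<n_Q$ and $|Y|>1-\min\{\|P\|,\frac13\}$.

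*Proof.* Put $X=Y\setminus U$. Its neighbourhood $B$ lies in $U\setminus Y$, so $\frac23\le|B|<|X|+\frac13$. By averaging, some $u\in B$ has $|N(u)\cap X|>1/3$. Place the $P$-seeds at $u$ and the $Q$-seeds at a neighbour $v\in X$ of $u$. Fix a price.

Suppose $N(u)\cap X\not\subseteq U_1$. Use the even route at $u$, and the odd route at $v$, whose option is at least $\frac43-|U|$. The credit is $\|Q\|$, and (5.1) applies.

Otherwise $|U_1\cap B|<2/3$, so $U_1$ traps neither $v$ nor any point of $X$. The even route at $v$, and the odd route at $u$ with option above $1/3$, give credit $\|P\|$. So we may assume that $\|P\|\le1/3$ and that (ii) holds.

If $Y\not\subseteq U_1$, use the odd route at both positions. The credit is $\nu>1/3$, and the connectors have mass at most $\|P\|$.

If $Y\subseteq U_1$, then $|U_1\cap B|<1/3$. So $v$ and a cheapest point of $Y$ have a common neighbour outside $U_1$. Put the even vertices of the shrubs at $v$ there, and their odd vertices on that cheapest point. Use the odd route at $u$. The credit is $\|P\|>1-|Y|$ at level $1$, and at least $\nu$ at all levels below $|Y|$. ∎

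### 5.2 Weights

A seed whose shrubs have mass $m$ has *weight* $w$ if, at any position $u$, their cost is at most $(m-w)\Pi+wq_u$. A set of seeds at fixed positions, with shrubs of mass $m$, has *excess* $\Gamma$ if their cost is at most $(m-\Gamma)\Pi+\Gamma M$. Weight is a special case of excess.

Since $\int_{2/3}^1\bigl(p^*(t)+p^*(1-t)+M\bigr)\,dt\le\Pi$, averaging over the levels gives the following.

**(5.3)** Suppose that at every level $t\in(\frac23,1)$, a family of mass $m$ can have credit $m/3$, using at most $m/3$ connectors with option $1-t$. Then its cost is at most $m\Pi$.

In the next two lemmas there are no leaky points, and all $Q$-seeds not at $x$ sit at one position $v$. Some $P$-seeds are *flexible*: they have weights, and we choose their positions among the neighbours of $v$. One seed may sit at $x$, with weight $s^*$. Otherwise $s^*=0$. The remaining seeds are *fixed* and have excess $\Gamma$.

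Let $\omega$ be the sum of $\Gamma$ and all weights. Let $c$ be the mass of the fixed shrubs plus all weights. We group flexible seeds of tiny weight into bundles of tiny weight, so that there are only finitely many flexible seeds.

**Lemma 5.3.** Let $u,u'$ be neighbours of $v$ with $|N(u)\cup N(u')|\ge1$. If a seed sits at $x$, let it be a $Q$-seed, and let $u,u'\in A$. Suppose $s^*\le\omega/3$, and every flexible weight $w$ satisfies
$$w+\Gamma<\tfrac23\omega\qquad\text{and}\qquad w<\tfrac13\omega+s^*.$$
Then there is a nearly good placement with positive weight at both $u$ and $u'$. If $u,u'$ are far, it is good.

*Proof.* Rescale the weights and costs so that $\omega=1$. Enumerate the flexible seeds of positive weight. There are at least two. In state $j$, the first $j$ of them sit at $u'$ and the others at $u$. We only consider states that use both positions.

Suppose no state is nearly good. Then each state has a price, not a multiple of an indicator of a set of measure $1$, such that
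$$\operatorname{cost}_{\rm fixed}(p)+\alpha q_u+\alpha'q_{u'}+s^*q_x\ge c\,\Pi ,$$
where $\alpha,\alpha'$ are the weights at $u,u'$. Replace $p$ by $(p-p^*(1-))_+$. This preserves the inequality, and the new price is non-zero. Now $q_x=0$ and $\min\{q_u,q_{u'}\}=0$.

As $w+\Gamma<2/3$, we have $q_u>0$ in the first state and $q_{u'}>0$ in the last. Also, one of the two is positive in every state. So there are consecutive states with prices $p,p'$, which we scale so that $q_u(p)=1=q_{u'}(p')$. Let $w$ be the weight of the seed that moves. Add the two inequalities, and write $\tilde\Pi$ and $\tilde M\ge1$ for the parameters of $\tilde p=p+p'$. By superadditivity,
$$\tilde\Pi\le\Gamma\tilde M+(1-\Gamma-s^*)+w. \tag{5.4}$$

Choose subsets $N\subseteq N(u)$ and $N'\subseteq N(u')$ of measure $2/3$, with $|N\cap N'|\le1/3$. Then $\tilde p\ge1_N+1_{N'}$, and $\tilde p\ge\tilde M$ on a set of measure $2/3$. Therefore
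$$\tilde\Pi\ge\tfrac43+\tfrac13(\tilde M-1)\qquad\text{and}\qquad\tilde\Pi\ge1+\tfrac23(\tilde M-1).$$
A convex combination gives $\tilde\Pi\ge1+\Gamma(\tilde M-1)+\min\{\frac13,\frac23-\Gamma\}$. This contradicts (5.4).

Finally, there is an exit from every set that does not contain $N(u)\cup N(u')$. ∎

**Lemma 5.4.** Let $v\in A$ be near all points of a set $S$ of measure $1$. Suppose a $P$-seed of weight $s^*>0$ sits at $x$, all flexible weights are at most $s^*$, and $\Gamma<\frac23\omega$. Then there is a nearly good placement. If the weight $s^*$ consists of leaves, then $T$ embeds in $G$.

*Proof.* By Lemma 4.1, the fixed seeds have a load that is at most $c-\eta$, for some $\eta>0$. We add the flexible weights one at a time, each spread over the neighbourhood of its position.

Suppose the current load $f$ is at most $c-\eta$, and the next weight is $w$. Then $\int_S(c-\eta-f)\ge s^*+w-\eta$. Choose a new position $u$ with density proportional to $W(v,\cdot)$. Each point of $S$ is near $v$, and so lies in $N(u)$ with probability at least $1/2$. Hence
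$$\mathbb E\int_{N(u)}\Bigl(c-\frac\eta4-f\Bigr)\ge\frac23\cdot\frac{3\eta}4+\frac{s^*+w-\eta}2\ge w .$$
So we can add $w$ while keeping the load at most $c-\eta/4$.

In the end the load $f$ has mass $c-s^*$ and stays below $c$ by a constant. The total cost is at most $(1-c)\Pi+\int pf+s^*q_x$. Subtracting $p^*(1-)$ from $p$, as above, shows that the placement is nearly good. If $s^*$ consists of leaves, then the placement is good for the tree without them, and we embed them last. ∎

## 6. Trees with no room to spare

**Proposition 6.1.** A set of positive measure in $A$ is leaky or has neighbours in $\Omega\setminus A$.

*Proof.* Otherwise $\Omega=A$, and all pairs of points are near. A non-leaf class with $\ell\le n$ can use the odd route. Any other non-leaf class has $\ell-r\ge n\ge r$ and can use the deep route. By (5.3), each seed has weight equal to the mass of its leaves.

Suppose some vertex has linearly many leaves. Let $P$ be the colour whose seeds have more weight, and put its heaviest seed at $x$. Then Lemma 5.4 embeds $T$. So every vertex has $o(k)$ leaves.

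Let $A_0\subseteq A$ consist of all but $o(k)$ vertices of $A$, with $\delta(G[A_0])\ge(\frac23-o(1))k$. Put $A'=D(A_0,0.35)\setminus\{x\}$. Then $|A'\setminus A|=o(k)$, so $\delta(G-A'-x)\ge0.31k$. Let $e=|A\setminus A'|$. We choose a vertex $y$ and a family $\mathcal F$ of its branches.

1. If some vertex has linear degree, let $y$ be such a vertex. Let $\mathcal F$ consist of linearly many non-leaf branches of order $O(1)$.
2. If $\Delta(T)=o(k)$ and $e=0$, let $y$ have the most leaves. Let $\mathcal F$ consist of all its branches.
3. If $\Delta(T)=o(k)$ and $e>0$, root $T$ anywhere. Let $y$ be a lowest vertex with more than $0.3k$ descendants, and let $\mathcal F$ consist of the branches below it.

Map $y$ to $x$. Embed the $e$ largest members of $\mathcal F$ greedily in $G-A'$, with their roots in $A\setminus A'$, stopping before their total order exceeds $0.3k$. If this uses linearly many vertices, the remaining tree $T'$ has mass below $1$, and Proposition 4.2 embeds it.

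Otherwise we must embed $T'$ in $H=G[(A\cap A')\cup\{x\}]$, and $|T'|\le|H|$. Let $s$ be $|H|-|T'|$ plus the number of leaves at $y$. Fix constants $\gamma'\ll\gamma\ll1$. Choose a subtree $R$ of order between $\gamma k$ and $2\gamma k$, consisting of a vertex $\rho$ and some non-leaf branches below it within $\mathcal F$. In cases 1 and 3, take $\rho=y$. Let $\sigma$ be the largest number of leaves at a vertex of $R-\rho$. Then $\sigma=o(k)$, and either $\sigma=O(1)$ or $\sigma\le s$.

We absorb by switching, as in [4]. Obtain $R'$ from $R$ by deleting $\gamma'k$ leaves in succession. Map $\rho$ to $x$ if $\rho=y$, and into $A_0$ otherwise. Embed each further vertex of $R'$ at a random unused neighbour in $A_0$ of the image of its parent. Whatever the history, this image is adjacent to any given vertex of $H$ with probability at least $0.01$.

By [10], a tree of order $m$ with $l$ leaves has at least $m/3-2l$ disjoint three-vertex paths whose middle vertices have degree two. So $R'$ contains an independent set $I$ of $\Omega(\gamma k)$ vertices that are either all leaves of $T$ or all middle vertices of such paths. Say that $q\in I$ *serves* $(u,w)$ if the image of $q$ is adjacent to $u$ and the images of its neighbours are adjacent to $w$.

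Call $w$ *bad* if, for some $u$, fewer than $10^{-9}\gamma k$ vertices serve $(u,w)$. By the inequalities of Azuma and Chernoff, this has probability at most $e^{-\Omega(k/(\sigma+1))}$. So we can choose the embedding with at most $s$ bad vertices.

Next consider $T'$ without $R-\rho$ and without the leaves at $y$. We embed it in the unused part of $H$ by Proposition 4.2, marking the image of $\rho$. Its mass is smaller than the measure of the host by at least $\gamma'$. After rescaling, the limit has degrees at least $\frac23-O(\gamma)$ and overlaps at least $\frac13-O(\gamma)$.

At every level below $1$, the odd and deep routes give credit at least a third of the mass, with no more connectors than credit. Both inequalities have slack independent of $\gamma$:

- In case 1, the shrubs at $x$ give credit at least half their mass, with fewer connectors than credit. They use the even route if $\ell\ge n$, and the odd route otherwise.
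- In cases 2 and 3, we have $r=0$. Use the odd route for classes with $n\ge0.4(\ell+n)$, and the deep route for the others.

So we get credit $\frac13+\varepsilon$ with at most $\frac13-\varepsilon$ connectors, where $\varepsilon\gg\gamma$. Hence the placement is good.

Now restore the $\gamma'k$ deleted vertices one at a time. Let $u$ be the image of the parent of the next one. There is an unused vertex $w$ that is not bad. Take $q\in I$ that serves $(u,w)$ and has not been moved. Move $q$ to $w$, and embed the new vertex at the old image of $q$. Finally, embed the leaves at $y$. ∎

**Proposition 6.2.** Suppose $\|P\|=0$, every vertex has $o(k)$ leaves, and there are no leaky points. Then $\Omega$ is not bipartite with sides $A$ and $B$ such that $|B|\le1$.

*Proof.* Suppose it is, and put $b=|B|$. Take vertex sets $A_0\subseteq A$ and $B_0$ representing the two sides, with minimum degree $(\frac23-o(1))k$ between them. Put $A'=D(B_0,b-0.65)$ and $B'=D(A_0,0.1)$. These differ from $A_0$ and $B_0$ in $o(k)$ vertices. Vertices outside $A'$ have at least $(1.31-b)k$ neighbours outside $B'$. Vertices outside $B'$ have at least $0.56k$ neighbours outside $A'$. Let $e=|A\setminus A'|$, and note that all but $o(k)$ vertices of $T$ are leaves in $Q$.

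**Case 1: $e\ge|P|$.** Every non-leaf branch meets $P$. So all non-leaf branches at one vertex can be given distinct roots in $A\setminus A'$.

Suppose a vertex $y\in P$ has non-leaf branches of total mass in $(0,0.55]$. Map $y$ to $x$, and send these branches through $A\setminus A'$, with $Q$ outside $A'$ and $P$ outside $B'$. The rest has mass below $1$, and its $Q$-vertices can be routed to any point of $A$.

If there is no such $y$, then $z\in Q$ and all its branches have order $o(k)$. Map $z$ to $x$, and send branches of mass $1.05-b$ through $A\setminus A'$, with $P$ outside $A'$ and $Q$ outside $B'$. The rest has mass below $b$, and its $Q$-vertices can be routed to any point of $B$.

In both situations, first embed the sent branches without their leaves in $Q$. Then embed the rest by Proposition 4.2. Finally, add the omitted leaves greedily.

**Case 2: $e<|P|$.** Now $|A\cap A'|\ge|Q|$. Map to $x$ a vertex of $P$ with the largest number $\sigma$ of leaves. Embed $T$ without its leaves in $Q$ randomly in $G[A_0,B_0]$, as in the previous proof. The image of a vertex of $P$ is adjacent to a given $w\in A'$ with conditional probability at least $0.01$. For $w\in A_0$, this probability is at least $\frac12-o(1)$.

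Call $w\in A\cap A'$ *bad* if the parents adjacent to it carry fewer than $0.005k$ leaves, or fewer than $0.4k$ leaves in case $w\in A_0$. By Azuma's inequality, the expected number of bad vertices is at most $ke^{-\Omega(k/\sigma)}\le\sigma$. Fix an outcome with at most $\sigma$ bad vertices.

We match the leaves into the unused part of $A\cap A'$. Every parent sees all but $0.34k$ of this set. By Hall's theorem, it suffices that every subset $Z$ with $|Z|\le0.34k$ is adjacent to parents carrying at least $|Z|$ leaves. If $|Z|\le\sigma$, the leaves at $x$ suffice. Otherwise $Z$ contains a vertex that is not bad, and if $|Z|>0.005k$ it contains one in $A_0$. ∎

## 7. The proof of Theorem 1.2

By Proposition 4.2, it suffices to find a good placement or an embedding of $T$.

### 7.1 Large seeds and leaky points

**Lemma 7.1.** If both colours are linear, then $\ell_y,n_y\le1/3$ for every seed $y$.

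*Proof.* Place $y$ at $x$, and the other seeds alternately at a point of $A$ given by Proposition 6.1 and at one of its neighbours. If $\ell_y>1/3$, the even route and (5.2) show that the placement is good.

So suppose $n_y>1/3\ge\ell_y$, say with $y\in Q$. Put $\theta=\min\{\|P\|,\frac13\}\ge r_y$. By Lemma 5.2(ii), every $U$ with $|U|\le1$ has $\operatorname{Tr}(U)\subseteq U$ or $|\operatorname{Tr}(U)|\le1-\theta$. So $e_U(x)\ge\min\{\theta,1-|U|\}$. Apply Lemma 5.1, with the odd route on a suitable proper fraction of the shrubs of $y$. The placement is nearly good.

It has exits too. If $e_U(x)=0$ and $|U|=1$, then $A\subseteq\operatorname{Tr}(U)\subseteq U$. This contradicts Proposition 6.1. ∎

Hence $T$ is splittable, whether or not both colours are linear.

**Corollary 7.2.** There are no leaky points, $\Omega$ is connected, and $|\Omega|>1$.

*Proof.* Suppose that points of some degree in $(0,\frac23)$ exist. Take a typical vertex $h$ representing one. Let $N_1$ be its neighbours in $S_i$, for a large fixed $i$. Let $N_2$ be a bounded set of its neighbours outside $S_j$, where $j\to\infty$ slowly. These sets can be chosen with total mass close to $2/3$, contradicting Lemma 3.3.

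Points of degree $0$ lie in $A$. If there are such points, or if $\Omega$ is disconnected, then $A$ splits into two linear sets that are remote from each other. This contradicts Lemma 3.3 with $h=x$. Finally, $|\Omega|>1$ by Proposition 6.1. ∎

### 7.2 Trees with a negligible colour class

Suppose $\|P\|=0$. All mass consists of leaves at $P$-seeds and of $Q$-vertices in non-leaf shrubs. Call the latter mass *soft*. The roots and $P$-vertices of these shrubs cost nothing. So if the $Q$-seeds sit at $v$ and the $P$-seeds at neighbours of $v$, the soft mass can be divided freely among the points of $N_2(v)$. Let $s\le1/3$ be the largest mass of leaves at one vertex.

**Claim.** There are non-touching points $a_1,a_2\in A$ with non-touching neighbours $b_1,b_2$.

*Proof.* Suppose $s=0$. Then $|N_2(v)|\le1$ for all $v$, or we are done. If all pairs in $A$ touch, then $N_2(a)=A$ for all $a\in A$. So $\Omega=A$, or $\Omega$ is bipartite with its other side of measure at most $1$. Section 6 excludes both. Thus $a_1,a_2$ exist. If all their neighbours $b_1,b_2$ touched, we would have $|N_2(b_1)|\ge4/3$.

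Now let $s>0$. By Lemma 5.4, no $a\in A$ is near a set of measure $1$. Here we treat the soft mass as flexible seeds of tiny weight. So there is a far pair $a_1,a_2\in A$.

Assume first that there are not three seeds with leaves of mass $1/3$ each. Then any two touching points are near. Otherwise we could split the mass between them by (2.1), and place the $Q$-seeds at a common neighbour. So $a_1,a_2$ do not touch.

Put $d_j(w)=|N(w)\cap N(a_j)|$. If all their neighbours $b_1,b_2$ touch, and hence are near, then $\int d_1d_2\ge\frac49\cdot\frac13$. A point with $d_1d_2>0$ is near both $a_1$ and $a_2$, so $d_1,d_2\le1/3$ there. Hence $a_1$ is near a set of measure $4/3$, a contradiction.

Assume now that there are three such seeds. Place one at $x$, postponing its leaves, and the other two at neighbours $b,b'$ of some $a\in A$. This is good unless $|N(b)\cup N(b')|=2/3$. So all neighbours of $a$ have the same neighbourhood, on which $W=1$. If $a_1,a_2$ touched, or if $b_1,b_2$ did, some point would be complete to $N(a_1)\cup N(a_2)$. We could then place all $P$-seeds at this point, which has degree above $1$. ∎

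Place $z$ at $x$. Let $(p_j,q_j)=(a_j,b_j)$ if $z\in Q$, and $(p_j,q_j)=(b_j,a_j)$ if $z\in P$. A branch *at $p_j$* has its $P$-seeds at $p_j$ and its $Q$-seeds at $q_j$, so all its mass can be put in $N(p_j)$. Postponing the leaves of $z$, we get a good placement from (2.1), unless $T$ has three thirds.

So suppose it does, and group all branches at $z$ into three parts $F_1,F_2,F_3$ of mass $1/3$. Put two parts at $p_1$ and $p_2$. Put the third at any point $p$, taken from $A$ if $z\in Q$, and from the neighbours of $A$ if $z\in P$. This is good unless $N(p)$ equals $N(p_1)$ or $N(p_2)$ and has measure $2/3$.

Hence $G$ has disjoint sets $N_1,N_2$ of mass $2/3$, and linear sets $P_1,P_2$, with the following property. Up to $o(k^2)$ edges, $P_j$ is complete to $N_j$ and has no neighbours in $N_{3-j}$. If $z\in Q$, then $P_j\subseteq A$, and we put $Q_j=N_j$. If $z\in P$, then $Q_j=A\cap N_j$ is linear.

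Let $F_j'$ be $F_j$ without its leaves in $Q$. We will embed $F_1',F_2'$ between $P_1$ and $Q_1$, and $F_3'$ between $P_2$ and $Q_2$, using typical vertices.

*Suppose $P_2\setminus N_1$ is linear.* Let $F_1,F_2$ be the two smallest parts. Embed $F_1',F_2'$, and add their leaves greedily, using $N_1$ whenever possible. This succeeds because $|F_1|+|F_2|\le\lfloor2k/3\rfloor$. Only $o(k)$ vertices outside $N_1$ are used. So $F_3$ embeds between $P_2\setminus N_1$ and $N_2$.

*Otherwise* we may assume $P_2\subseteq N_1$, and hence $P_1\subseteq N_2$. Put $\tau_j=|P\cap F_j|$ and $\tau=\sum\tau_j\ge3$. By averaging, we can number the parts so that
$$|Q\cap(F_1\cup F_2)|+\tau_3\le(2k-\tau)/3 .$$
Take disjoint random samples of size $10\tau$ from $P_1,Q_1,P_2,Q_2$. The sample from $P_1$ is expected to send $o(\tau^2)$ edges to the samples from $P_1$ and $Q_2$. The samples from $P_j$ and $Q_j$ are expected to span $o(\tau^2)$ non-edges. After deleting $o(\tau)$ atypical vertices, we embed all three $F_j'$ greedily in the samples.

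Each used vertex of $P_1$ now has at most $\lfloor\tau/100\rfloor\le\tau/3-1$ used neighbours in $P_1\cup Q_2$. When we add a leaf of $F_1\cup F_2$, the image of its parent therefore has at most
$$1+\Bigl(\frac{2k-\tau}3-1\Bigr)+\Bigl(\frac\tau3-1\Bigr)=\frac{2k}3-1$$
used neighbours, counting $x$. So a free neighbour exists. We again prefer $N_1$. Finally, the leaves of $F_3$ go to $N_2$.

**From now on both colours are linear.** In particular, $\ell_y,n_y\le1/3$ for all seeds $y$.

### 7.3 Small separators

**Lemma 7.3.** If $|U|\le1$ and $\operatorname{Tr}(U)$ is a non-null subset of $U$, then $|\operatorname{Tr}(U)|\le|U|-\frac13$.

*Proof.* Suppose not. Put $Z_1=\operatorname{Tr}(U)$, let $S$ consist of the other points with neighbours in $Z_1$, and let $Z_2$ be the rest. Then $\sigma=|S|<1/3$, and each point of $Z_j$ has degree at least $\frac23-\sigma>\frac13$ into $Z_j$. As $\Omega$ is connected, there is $h\in S$. The numbers $c_j=|N(h)\cap Z_j|$ are positive, with sum above $1/3$.

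Split the branches at $z$ by Lemma 2.1. If $T$ has three thirds, put two of them in group 1 and one in group 2. Place $z$ at $h$, and the seeds of group $j$ on an edge inside $Z_j$. Let $B_j$ be the mass of the branches in group $j$ that are not shrubs of $z$. Fix a price.

First suppose that $U_1$ traps a point or a position in some $Z_i$. Let $t_0$ be the infimum of the levels at which this happens, and put $j=3-i$. Then $|U_t\cap Z_j|\le t-\frac23$ for $t\ge t_0$. So every point of $Z_j$ has a neighbour in $Z_j\setminus U_1$. At level $1$ we thus get credit for $B_j$, and for the non-root vertices of any shrubs of $z$ rooted in $Z_j$. Group $j$ gives credit above $\frac13-c_j$ in this way.

- If $t_0<\frac23+c_j$, root all shrubs of $z$ at a cheapest point of $N(h)\cap Z_j$. At levels below $\frac23+c_j$, the roots count too. So the credit there is at least the mass of group $j$.
- If $t_0\ge\frac23+c_j$, use the roots of the non-leaf shrubs of $z$ in group $j$ as connectors with option $c_j$. This handles the levels $t\ge t_0$. Below $t_0$, nothing in $Z_1\cup Z_2$ is trapped. So the even or odd route gives credit $B_i/2$, and the other shrubs of $z$ can use the odd route. These options exceed $1/3$. The total credit is at least $B_j+\frac12B_i+n_z\ge\frac13+\frac12(B_j+n_z)$, plus the non-root even mass of the shrubs of $z$ in group $j$. This exceeds $1/3$, and we apply the routes to a fraction just large enough.

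Now suppose nothing in $Z_1\cup Z_2$ is trapped by $U_1$. The same routes give credit $\frac12(B_1+B_2)+n_z\ge1/3$ at level $1$. Equality requires $\ell_z=1/3$ and $n_z=0$, and then $B_1,B_2>0$. In that case, since $2(\frac23-\sigma)>\frac23$, there are $j$ and $\varepsilon>0$ such that every point of $Z_j$ has a neighbour in $Z_j\setminus U_{2/3+\varepsilon}$. Putting a small fraction of $B_j$ entirely outside $U_{2/3+\varepsilon}$ gives the missing strict inequality.

So (a) and (b) hold, with one possible exception: $T$ has three thirds, and the credit at level $2/3$ is exactly $1/3$. If the placement is not good, then all routes of group 1 put their mass inside one set of measure $2/3$. This set traps something in $Z_1$, and so lies in $Z_1\cup S$.

Regroup the branches into three parts of mass $1/3$. Whichever two are smallest, we may take them as group 1 in the argument above. Embed all but $\varepsilon k$ of their vertices by Proposition 4.2, with at most $\varepsilon k$ vertices outside $Z_1\cup S$. Complete these two parts greedily.

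Delete from $G$ the vertices representing $Z_1\cup S$, together with the $o(k)$ further vertices that have many neighbours in $Z_1$. The remaining graph has minimum degree at least $(\frac23-\sigma-o(1))k$. It contains at most $2\varepsilon k$ used vertices, and about $c_2k$ neighbours of the image of $z$. For small $\varepsilon$, the third part embeds there greedily. ∎

### 7.4 Consequences of high connectivity

**Lemma 7.4.** Consider a family of shrubs at one position $u$, and put $\mu=\min\{\ell,n\}$. At every level $t\in[\frac23,1)$ it can have credit $\mu$, using at most $\mu$ connectors with option $1-t$. Its cost is at most
$$2\mu\Pi+(\ell-n)q_u\quad\text{if }\ell\ge n,\qquad\qquad 2\mu\Pi+(n-\ell)M\quad\text{if }\ell<n .$$

*Proof.* If $U_t$ does not trap $u$, use the even route. So suppose it does. We claim that $e_{U_t}(u)\ge1-t$. If $\operatorname{Tr}(U_t)\subseteq U_t$, this follows from Lemma 7.3. Otherwise, take a trapped point outside $U_t$. Its neighbours are untrapped, and they meet $N(u)$ in measure at least $\frac43-t$.

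Put the leaves at price $q_u$. For a class with $\ell\le n$, use the odd route, with all even vertices as connectors. For the remaining class, let $w_0$ be a cheapest point of $N(u)$, and let $w\notin U_t$ be the point used by the odd route.

- If $w_0$ is untrapped, put the even vertices on $w_0$ and the odd vertices outside $U_t$.
- If $w$ is untrapped, use the odd route, and put the non-root even vertices outside $U_t$ too.
- Otherwise $w_0$ and $w$ are near, and we use the deep route.

In each case the credit is at least $n$, the connectors have mass at most $\mu$, and all other vertices cost at most $q_u$.

Let $E$ be the second term of the claimed bound. At every level, the cost is thus at most $\mu(p^*(t)+p^*(1-t))+E$. The greedy cost is at most $2\mu M+E$. Average the first bound over $t$ with weight $2/3$, and give the second bound weight $1/3$. ∎

Call $v$ *enclosed* if $|N(v)\cup N_2(v)|\le1$. Suppose the $Q$-seeds sit at a point $v$ that is not enclosed, the $P$-seeds sit at a neighbour of $v$, and $n_Q>0$. Then there is an exit from every set of measure $1$. Indeed, vertices of $P$ can reach $N(v)$, and odd vertices at $v$ can reach $N_2(v)$.

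**(7.1)** Not all points are enclosed.

Otherwise, as $\Omega$ is connected and $|\Omega|>1$, there is a shortest path $v\,b\,c\,w$. The set $N(b)\cup N(c)$ has measure at most $1/3$ outside each of the disjoint sets $\bar N(v)$ and $\bar N(w)$. So $N(b)=N(c)$. But only $c$ has neighbours at distance three from $v$, a contradiction.

Name the colours so that $\|P\|\le\|Q\|$ in Cases 2 and 3 below. We distinguish three cases.

**Case 1.** $\|P\|,\|Q\|>1/3$.

**Case 2.** $\|P\|\le1/3$, and $\nu\le\frac13$ or $\nu<\frac13+\frac23\ell_Q$.

**Case 3.** $\|P\|\le1/3$, $\nu>\frac13$ and $\nu\ge\frac13+\frac23\ell_Q$.

### 7.5 Cases 1 and 2

In Case 1, Lemmas 5.2(i) and 7.3 give $e_U(u)\ge1-|U|$ for all positions $u$ and all $U$ with $\frac23\le|U|<1$. So the odd route is always available.

If $\nu>1/3$, we finish by Lemma 5.1. If some seed has linear degree, place it at $x$, let $\mathcal A$ be a small fraction of its shrubs using the even route, and apply (5.2). Otherwise $r=0$, so no connectors are needed, and (7.1) provides exits.

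So $\nu\le1/3$ in Case 1. By Lemma 7.4, each seed with $\ell_y>n_y$ has weight $\ell_y-n_y$. By (5.3), all other seeds have weight $0$. Let $P$ be the colour with more weight, and make its seeds of positive weight flexible. Then $\Gamma$ is the weight of $Q$.

In Case 2, let the $P$-seeds with $\ell_y>n_y$ be flexible, with weight $\ell_y-n_y$. Fix the other $P$-seeds at a common position. By Lemma 7.4, we can take
$$\Gamma=|\ell_Q-n_Q|+\sum_{y\in P}(n_y-\ell_y)_+ .$$

In both cases put $d=1-\omega$. Then $d\le2/3$, and the following holds.

**(7.2)** At every level $t\in[\frac23,1)$ there is credit at least $d/2$, using no more connectors than credit, all with option $1-t$. A seed of positive weight contributes $n_y$ to it.

Let $s$ be the largest weight, and $y^*$ a seed that has it. If $s+d/2>1/3$, place $y^*$ at $x$. Then Lemma 5.1, (7.2) and (5.2) finish the proof. Hence
$$s\le\tfrac13-\tfrac d2=\tfrac\omega3-\tfrac d6. \tag{7.3}$$

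**Lemma 7.5.** If all pairs in $A$ are near, $y^*$ is flexible and $\Gamma<\frac23\omega$, then there is a good placement.

*Proof.* Put the $Q$-seeds at a point $v\in A$ with neighbours outside $A$. If $s>0$, use Lemma 5.4 and (5.2).

If $s=0$, we may assume that no flexible seed has linear degree, so their shrubs have $r=0$. Place all $P$-seeds at a neighbour of $v$. Flexible shrubs can use the deep route to any point of $A$, with fewer connectors than credit. With (7.2), the credit is at least $(\omega-\Gamma)+d/2>1/3$, so Lemma 5.1 applies. These shrubs give an exit from every $U\ne A$, and the vertices of $P$ give an exit from $A$. ∎

**Lemma 7.6.** If the largest flexible weight $s'$ satisfies $s'<\omega/3$ and $s'+\Gamma<\frac23\omega$, then there is a good placement.

*Proof.* By Lemma 5.3, we may assume that touching points are near. We first show that touching is transitive.

Suppose $u'$ touches $u$ and $u''$, while $u,u''$ do not touch. Then $N(u')$ has measure exactly $1/3$ in each of $N(u)$ and $N(u'')$, and both unions $N(u)\cup N(u')$ and $N(u')\cup N(u'')$ have measure $1$. Put $C_1=\bar N(u)\cap\bar N(u')$ and $C_2=\bar N(u')\cap\bar N(u'')$.

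Lemma 5.3 applies to $u,u'$ and any $v\in C_1$. It gives a placement that can only lack an exit from $N(u)\cup N(u')$. Vertices of $P$ can reach $N(v)$, so this set traps $C_1$. Likewise, $N(u')\cup N(u'')$ traps $C_2$.

Points of $C_1$ and $C_2$ touch, so there are edges between these sets. A point of $C_1$ with a neighbour in $C_2$ is near $u''$, and so is complete to $C_2$, which must have measure $1/3$. By symmetry, $C_1$ is complete to $C_2$ and has measure $1/3$. Each $v\in C_1$ then has degree exactly $1/3$ into $\bar N(u)$.

A point of $C_0=\bar N(u)\setminus C_1$ is near $v$ and has no neighbours in $C_2$. So it is adjacent to all neighbours of $v$ in $\bar N(u)$. A neighbour of $v$ in $C_1$ would therefore be complete to $C_0$, and would have no neighbours in $C_1$, which is absurd. So $C_1$ is independent, and so is $C_2$. But then points of $C_1$ and $C_2$ do not touch, a contradiction.

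Thus either all pairs of points are near, or $\Omega$ is bipartite and all pairs on the same side are near. If all pairs in $A$ are near, apply the proof of Lemma 7.5 with $s'$ in place of $s$. Otherwise $A$ meets both sides, in sets $A_1,A_2$ with $|A_1|\ge1/2$.

In Case 1, any edge of $\Omega$ gives a good placement, as each side receives mass below $2/3$. In Case 2, place the seed $z'$ of Lemma 2.2 at $x$. Root its two groups in $A_1$ and $A_2$, with the bulk of its shrubs in $A_1$. Again each side receives mass below $2/3$. The even vertices of the shrubs of $z'$ have mass at most $1/3<|A_1|$ in $A_1$, and tiny mass in $A_2$. So the placement is good. ∎

**Finishing Case 2.** Put $\mu_P=\sum_{y\in P}\min\{\ell_y,n_y\}$. Then
$$\Gamma+\tfrac d6=\begin{cases}\nu-\tfrac23\ell_Q-\tfrac23\mu_P&\text{if }n_Q>\ell_Q,\\[2pt] \|P\|-\tfrac23n_Q-\tfrac23\mu_P&\text{otherwise.}\end{cases}$$
This is at most $1/3$, with equality only if $d=0$. By (7.3), Lemma 7.6 applies unless $d=0$ and $s=1/3$.

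In that situation, place $y^*$ at $x$, the $Q$-seeds at some $a\in A$ as in (5.2), and the other $P$-seeds at a neighbour $b$ of $a$. Choose $b$ with $|N(a)\cup N(b)|>2/3$, which is possible by Corollary 7.2. The seed $y^*$ gives credit $1/3$, so we only need some more credit at level $2/3$.

The seeds at $b$ have positive even mass, because $\Gamma\le1/3$. If $n_P>0$, Lemma 7.4 gives the extra credit. Otherwise $\ell_Q>0$, and one of $a,b$ is untrapped at that level.

**Finishing Case 1.** If $\Gamma\le\omega/3$, then $d>0$, since otherwise $\Gamma=\|P\|>1/3$. So Lemma 7.6 applies by (7.3).

Hence each colour has weight strictly between $\omega/3$ and $\frac23\omega$, and we rename the colours freely. A placement is good if, for every $t\in[\frac23,1]$, the weight at positions trapped by $U_t$ is below $\omega t$. So all adjacent points are near.

By Lemma 7.5, there is a far pair $a_1,a_2\in A$. If they touch, place $y^*$ at $x$, and the other seeds of its colour at a common neighbour of $a_1,a_2$. Then Lemma 5.3 applies. So far pairs in $A$ do not touch.

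After swapping the indices if necessary, $a_2$ has a neighbour $b_2$ that is far from $a_1$. Otherwise, every point of $\bar N(a_1)\cup\bar N(a_2)$ would be near both $a_1$ and $a_2$, and would have all its neighbours in this set. The set would be all of $\Omega$, yet some points are far from $a_1$. Also choose a neighbour $b_1$ of $a_1$ with $|N(a_1)\cup N(b_1)|>2/3$.

Place at $x$ a seed whose branches in the skeleton have weight at most $\omega/2$ each. It can be chosen not to be a double seed. Split these branches into two groups of positive weight, and place group $j$ on the edge $a_jb_j$. By (2.1), both groups can have weight below $\frac23\omega$, unless there are three branches of weight $\omega/3$. In that event, let group 1 consist of two of them that together have weight in both colours. In either event we can arrange that $a_1$ carries positive weight.

At a level $t<1$, trapped positions overlap in measure above $1/3$. As $b_j$ is near $a_j$, it cannot be trapped together with $a_{3-j}$. So the trapped positions lie within $\{a_1,b_1\}$, $\{a_2,b_2\}$ or $\{b_1,b_2\}$. At level $2/3$, the positions $a_1,b_1$ are not both trapped. Hence the placement is nearly good. It has exits because $a_1$ is far from both $a_2$ and $b_2$.

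### 7.6 Case 3

Write $\ell=\ell_Q$ and $g=\frac13-\ell-\min\{\ell_P,n_P\}$. The hypotheses give $n_Q-\ell>g$ and $n_Q-\ell\ge g+\frac23\ell$. For $\ell>0$ we have
$$\frac{g\ell}{g+\frac23\ell}\le\frac{\ell(1-3\ell)}{1-\ell}<\frac19 .$$
So we can choose $\varphi\in(0,1)$ with $\varphi(n_Q-\ell)>g$ and $\varphi\ell<1/9$. Then choose $\theta$ with
$$\varphi\ell<\theta<\tfrac16\qquad\text{and}\qquad 2\theta+\ell<\tfrac13+(1-\varphi)\ell .$$

Place the $Q$-seeds at a point $v$ and the $P$-seeds at a neighbour. Suppose a fraction $\varphi$ of the shrubs at $v$ can use the odd route. Applying Lemma 7.4 to all other shrubs, we then get total credit above $1/3$.

Call $v$ *narrow* if there is a set $U^v$ with $e_{U^v}(v)<\min\{\theta,1-|U^v|\}$. Put
$$Y^v=N(v)\cap\operatorname{Tr}(U^v),\qquad X^v=Y^v\setminus U^v .$$
Then $|Y^v|>\frac23-\theta>\frac12$. By Lemma 7.3, some trapped point lies outside $U^v$. Its neighbours are untrapped, so $|\operatorname{Tr}(U^v)\cap U^v|\le|U^v|-\frac23$. It follows that $|X^v|>1/3$.

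**Claim 1.** All points are narrow, and none is enclosed.

*Proof.* If $v$ is not narrow, the above placement is nearly good by Lemma 5.1. So $v$ is enclosed.

If $v$ is enclosed, then no neighbour $b$ of $v$ is narrow. Otherwise $X^b$ would meet $N(v)$, as $|N_2(v)\setminus N(v)|\le1/3$. A point in the intersection would be near $b$, because both are trapped by $N(v)\cup N_2(v)$. But its overlap with $b$ is below $\theta$.

By connectivity, one enclosed point would thus force all points to be enclosed, contrary to (7.1). ∎

**Claim 2.** No point $v$ is near a set of measure above $1-(1-\varphi)\ell$.

*Proof.* Otherwise, the fraction $\varphi$ can use the odd route, with option $1/3$, at all levels up to slightly above $1-(1-\varphi)\ell$. If $\ell=0$, Lemma 5.1 applies at once. If $\ell>0$, let $\mathcal A$ consist of the other shrubs at $v$. They have credit $(1-\varphi)\ell$ with fewer connectors, since $n_Q>\ell$. So Lemma 5.1 applies again. Claim 1 provides exits. ∎

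Choose $a_1\in A$ and $a_2\in A\setminus U^{a_1}$. Then $Y_1=Y^{a_1}$ and $Y_2=Y^{a_2}$ are disjoint, and all pairs within $Y_j$ are near. Choose $b_j\in X^{a_j}$. Place the seed $z'$ of Lemma 2.2 at $x$, and place its group $j$ on the edge $a_jb_j$. Measure depth from $z'$. Each of the two new colours consists of the vertices of even depth in one group and those of odd depth in the other. Each has mass above $1/3$.

Fix a price, and put $U=U_1$. By Lemmas 7.3 and 5.2(ii), we have $e_U(x)\ge\|P\|$. So the shrubs of $z'$ can use the odd route with option $\|P\|$, and the even route at all levels below $1$. For the other shrubs we observe the following.

- If $Y_j\not\subseteq U$, the vertices of even depth in group $j$ can be put outside $U$. Use the even route at $a_j$, and the odd route at $b_j$ with option $1/3$.
- If $Y_j\subseteq U$, the vertices of odd depth in group $j$ can be put outside $U$. Indeed, points of $X^{a_j}$ have no neighbours in $Y_j$, so neither they nor $b_j$ are trapped. Use the even route at $b_j$, and the odd route at $a_j$ with option $1/3$.

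As $|Y_1\cup Y_2|>1$, at most one $Y_j$ lies in $U$. If exactly one does, we get credit for one of the new colours. If neither does, we get credit for all vertices of even depth, which suffices if $z'\in Q$.

So suppose that neither does and that $z'\in P$. The seeds at $a_1,a_2$ are then $Q$-seeds. If $e_U(a_j)>\ell$ for both $j$, all shrubs can use the odd route, and the credit is $\nu>1/3$.

Otherwise, say $e_U(a_1)\le\ell$. Then $U$ traps neither $b_2$ nor any point of $Y_2$. Indeed, such a point would be near all of $Y_2\cup(Y_1\cap\operatorname{Tr}(U))$. This set has measure above $\frac43-2\theta-\ell>1-(1-\varphi)\ell$, contradicting Claim 2. So we get credit for the vertices of odd depth in group 2 and those of even depth in group 1, which form one of the new colours.

In every case the credit exceeds $1/3$. The connectors are roots of non-leaf shrubs, so their mass is at most $\|P\|\le1/3$. Their options are at least $\|P\|$, except possibly for connectors of mass at most $\ell$, whose options exceed $\ell$. Applying the routes to a fraction slightly below $1$ gives (a), and (b) for $t<1$. As $\ell_{z'}\le1/3$, some of the credit survives at level $1$. So the placement is good.

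This finishes the proof of Theorem 1.2. ∎

## 8. Concluding remarks

### 8.1 Small trees

Our argument uses compactness and gives no value for $k_0$. Conjecture 1.1 remains open for small $k$. It would be interesting to know whether the counting method behind the Erdős–Sós theorem [17, 18] can reach it.

### 8.2 Smaller minimum degree

Besomi, Pavez-Signé and Stein [3] proposed that $\delta(G)\ge(1+\alpha)\frac k2$ and $\Delta(G)\ge2(1-\alpha)k$ should suffice, for $\alpha\in[0,\frac13)$. For large $k$, Theorem 1.2 confirms their expectation that the required maximum degree drops to $k$ at $\alpha=\frac13$. We do not settle the range $\alpha<\frac13$. The later parts of our proof rely on the fact that two near points share at least half of their neighbours, and this fails below $2/3$.
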